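\documentclass[a4paper,10pt]{amsart}
\usepackage[british]{babel}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{On the breakdown of genuinely non--linear plane waves of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
John's theorem, and its refinement by Christodoulou and Perez, show that small compactly supported data for a genuinely non--linear strictly hyperbolic system in one space dimension lead to a shock. We remove the smallness assumption. A non--constant global $C^1$--solution with values in a given compact set and with given states at infinity exists if and only if these states are joined, within that set, by a non--constant fan of rarefaction waves. For systems with a convex entropy, every non--zero compactly supported solution breaks down, with no a--priori bound assumed and with genuine non--linearity required only at the trivial state. We bound the lifespan by the optimal power of the total variation, and we show that every long--lived solution ends in a shock. Two examples show that John's theorem is false in general for large data, and for small periodic data. The results apply to electromagnetic plane waves in non--linear crystals.
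\end{abstract}

\maketitle

\section{Introduction}

Compression in a genuinely non--linear wave steepens until the wave breaks. For two equations, Riemann invariants turn this picture into a proof \cite{Lax64}. With three or more, two waves can feed a third, and it is no longer clear that steepening prevails. John \cite{John} proved that it does for compactly supported data which are small in $C^2$. Christodoulou and Perez \cite{CP} then described the breakdown for data $\eps f_0$, with $\eps$ small depending on the profile $f_0$. The solution stays regular in characteristic coordinates, while the inverse density of one family of characteristics tends to zero.

The small data theory has been extended to systems with linearly degenerate fields \cite{Liu79}, to the exact asymptotics of the lifespan \cite{Hor}, and to data of small variation without compact support \cite{Dai}. For large data, there are results for gas dynamics \cite{CPZ} and for data subject to integral conditions \cite{Sid}. For general systems, Li, Xu and Yin \cite{LXY} and Anderson, Chaturvedi and Graham \cite{ACG} prove shock formation near particular breaking waves of large size. To our knowledge, it has not been decided whether \emph{every} compactly supported disturbance breaks down when $N\geq3$, even among solutions of small amplitude. The difficulty is that resonance can amplify the total variation of such solutions by arbitrarily large factors \cite{JMR}.

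We answer this question. The only obstruction to breakdown, for solutions confined to a compact set of states, is a closed chain of rarefaction curves. Such chains can exist, but not in a small ball, and not in the presence of a convex entropy. Moreover, there is a dichotomy. Either the solution breaks down within a time comparable to the size of its data, or its total variation was small from the start and it ends in a shock of the kind described in \cite{CP}. We make no claim about the mechanism of breakdown in the first case.

The proof does not follow the solution forward in time. It starts from the quiet region at $x=+\infty$ and moves sideways, through the rays $x=\xi t$. Exchanging $x$ and $t$ is a classical device, as in the proof that a simple wave adjoins any constant state \cite{Lax57}, but it fails at characteristic directions. The main new step is Lemma~\ref{lem:cross}, which crosses them. The waves parallel to a ray cannot be seen from that ray. They are controlled by the fact that they have not broken.

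The other ingredients are known. We use John's decomposition of waves and the Riccati argument of \cite{John,Hor}, whose integrated form is a version of the decay estimate of \cite{BC}. We also use the form of Glimm's interaction estimate \cite{Gli} given for classical solutions in \cite{Sch,Zhou}. For entropy solutions of small variation, convergence to the solution of the Riemann problem is due to Liu \cite{Liu77}.

Section~\ref{sec:prelim} fixes the notation and states the results. Section~\ref{sec:var} contains the estimates on the variation. Section~\ref{sec:long} determines the long--time behaviour and bounds the lifespan, and Section~\ref{sec:shock} describes the shock. The two examples are in Section~\ref{sec:examples}, and the application to crystals is in Section~\ref{sec:crystal}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Cauchy problem}

Let $\Omega\subset\R^N$ be open and $a\in C^2(\Omega;\R^{N\times N})$. A \emph{solution} on $[0,T)$ is a map $u\in C^1(\R\times[0,T);\Omega)$ with
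\begin{equation}\label{eq:pde}
\partial_tu+a(u)\partial_xu=0,\qquad u(\cdot,0)=f .
\end{equation}
It is \emph{global} if $T=\infty$. We fix an open set $U\subset\Omega$ on which $a$ has real eigenvalues $\lambda_1>\dots>\lambda_N$, all genuinely non--linear. No hyperbolicity is assumed outside $U$. We normalise the eigenvectors by
\[
d\lambda_i\,e_i=1
\]
and write $e^{\star i}$ for the dual basis. These are $C^1$ on $U$. The sign is opposite to that in \cite{CP}.

We call $f\in C^1(\R;\Omega)$ \emph{admissible}, with \emph{end states} $u_\pm\in U$, if
\begin{equation}\label{eq:adm}
\lim_{x\to\pm\infty}f(x)=u_\pm,\qquad \lim_{R\to\infty}\int_{R\leq|x|\leq2R}|f'|\,dx=0 .
\end{equation}
The second condition holds if $f$ has finite total variation, or if $f'=o(1/|x|)$.

\subsection{Fans}\label{sub:fans}

A \emph{fan} from $u_-$ to $u_+$ is a Lipschitz map $V:\R\to U$, equal to $u_\pm$ near $\pm\infty$, such that
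\begin{equation}\label{eq:fan}
\bigl(a(V(\xi))-\xi\bigr)V'(\xi)=0\quad\text{for almost every }\xi .
\end{equation}
It is \emph{closed at $u_+$} if it is non--constant and $u_-=u_+$.

The compact sets $E_i=\{\xi:\lambda_i(V(\xi))=\xi\}$ are disjoint. Almost everywhere, $V'=e_i(V)$ on $E_i$ and $V'=0$ off their union. Each $E_i$ is an interval. Indeed, in a bounded component of its complement, $\lambda_i(V)-\xi$ would have slope $-1$ near both ends, and would therefore change sign. Thus a fan is piecewise $C^1$: it is a solution of the Riemann problem made of rarefaction waves alone.

If $0\in U$, the linear function $\sum_je^{\star j}(0)$ increases along every $e_i$ near $0$. Hence \emph{a sufficiently small ball about $0$ contains no closed fan}.

\subsection{Characteristics (cf.~\cite{John,CP})}

Wherever $u\in U$, put
\[
w^i=e^{\star i}\partial_xu,\qquad \omega^i=e^{\star i}du=w^i(dx-\lambda_i\,dt),\qquad
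\widehat w_i=\sum_{m\neq i}|w^m|,\qquad q=\sum_{l<m}|w^lw^m| .
\]
Label the $i^{\rm th}$ characteristics $x=X_i(z_i,t)$ by their position $z_i$ at a reference time, which is $t=0$ unless stated otherwise. Let $\rho_i=\partial X_i/\partial z_i>0$ be their inverse density, and let $v^i=\rho_iw^i$. Then $\omega^i=v^i\,dz_i$.

Since $\omega^i$ is the pull--back of a $C^1$--form by a $C^1$--map, we have, in the sense of distributions,
\[
d\omega^i=\sum_{l<m}\gamma^i_{lm}w^lw^m\,dt\wedge dx,\qquad \gamma^i_{lm}=(\lambda_m-\lambda_l)\,de^{\star i}(e_l,e_m).
\]
The coefficients are continuous. So the following equations hold classically, a dot denoting the derivative along an $i^{\rm th}$ characteristic:
\begin{align}
\dot\rho_i&=v^i+\alpha_i\rho_i,\qquad \dot v^i=\rho_i\sum_{l<m}\gamma^i_{lm}w^lw^m,\label{eq:rv}\\
\dot w^i&=-(w^i)^2+\widetilde\alpha_iw^i+h_i,\qquad h_i=\sum_{l<m,\ l,m\neq i}\gamma^i_{lm}w^lw^m .\label{eq:w}
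\end{align}
Here $\alpha_i$, $\widetilde\alpha_i$ and $\dot\lambda_i$ are linear in $(w^m)_{m\neq i}$, with coefficients depending on $u$. They are bounded by $C\widehat w_i$ while $u$ stays in a compact subset of $U$.

\subsection{Statement of results}

\begin{theorem}\label{thm:global}
Let $\KK\subset U$ be compact and $u_\pm\in\KK$. The following are equivalent.
\begin{enumerate}
\item There is a non--constant global solution with values in $\KK$ whose data are admissible with end states $u_\pm$.
\item There is a non--constant fan from $u_-$ to $u_+$ with values in $\KK$.
\end{enumerate}
If they hold, the data in \textup{(1)} can be chosen with $f'$ compactly supported. For every solution as in \textup{(1)}, $u(\xi t_n,t_n)$ converges locally uniformly to a fan as in \textup{(2)}, along some sequence $t_n\to\infty$.
\end{theorem}

For the main theorem, let $0\in U$ and assume \emph{one} of the following.
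\begin{itemize}
\item[(A)] $\KK\subset U$ is a compact set which contains $0$ and contains no fan closed at $0$. Only solutions with values in $\KK$ are considered.
\item[(B)] There are $\eta,\psi\in C^1(\Omega)$ with $d\psi=d\eta\,a$, $\eta(0)=\psi(0)=0$ and $\eta>0$ on $\Omega\setminus\{0\}$. All solutions are considered.
\end{itemize}
Small balls satisfy (A) for every system. Conservation laws with a strictly convex entropy on a convex set $\Omega$ satisfy (B), after subtracting the affine part of the entropy at $0$. In (B), $U$ may be an arbitrarily small neighbourhood of $0$.

\begin{theorem}\label{thm:main}
Assume \textup{(A)} or \textup{(B)}. There is a constant $C_0$, depending only on $a$ and on $\KK$ or $(\eta,\psi)$, such that the following hold for every solution on $[0,T)$ with $f\not\equiv0$.
\begin{enumerate}\renewcommand{\theenumi}{\roman{enumi}}
\item If $f$ is admissible with end states $0$, then $T<\infty$.
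\item Let $f$ be supported in $[-\ell,\ell]$, and let $\vartheta=\int|f'|\,dx$. Put $L=\ell$ in case \textup{(A)} and $L=\ell+\int\eta(f)\,dx$ in case \textup{(B)}. Then
\[
T\leq C_0\Bigl(L+\frac\ell\vartheta\Bigr).
\]
\item If in addition $T\geq C_0L$, then $\vartheta\leq C_0\ell/T$. On its maximal interval of existence $[0,t_\star)$, the solution satisfies $|u|\leq C_0\vartheta$, and it ends in a shock in the following sense. Let $\RR_i$ be the strip $\{|z_i|\leq C_1\ell\}$, where $C_1$ is a constant depending only on $a$.
\begin{enumerate}
\item All $\rho_i$ and $v^i$ are bounded, and $w^i$ is bounded outside $\RR_i$.
\item There are $i$ and $z$ with $\rho_i(z,t)\to0$ as $t\nearrow t_\star$. With $W_0=\max_{i,x}|w^i(x,0)|$ and $W_0^-=\max_{i,x}(-w^i(x,0))$,
\[
\bigl|t_\star^{-1}-W_0^-\bigr|\leq C_0\vartheta W_0 .
\]
\item Let $a\in C^3$ and $f\in C^2$. Then all $\partial_xw^j$ are bounded outside $\bigcup_k\RR_k$. Inside $\RR_i$, the functions $\rho_j$ and $v^j$, for all $j$, have bounded first derivatives with respect to $(z_i,t)$.
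\end{enumerate}
\end{enumerate}
\end{theorem}

The data $\eps f_0$ of \cite{CP} have lifespan comparable to $1/\eps$. They fall under (iii) and show that the order $\ell/\vartheta$ in (ii) is optimal. Statements (a)--(c) are the three conclusions of the main theorem of \cite{CP}, with strips wider by a fixed factor and with one more derivative of $a$ in (c). The constant $C_0$ comes from a compactness argument and is not explicit.

Neither the condition on fans nor a condition at infinity can be dispensed with.

\begin{theorem}\label{thm:examples}
Let $N=3$.
\begin{enumerate}\renewcommand{\theenumi}{\roman{enumi}}
\item There is a smooth system, genuinely non--linear and uniformly strictly hyperbolic on all of $\R^3$, which has a non--zero global solution with compactly supported data.
\item There is a smooth system, genuinely non--linear and strictly hyperbolic near $0$, which has non--constant smooth global solutions, $2\pi$--periodic in $x$ and arbitrarily small in any $C^k$--norm.
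\end{enumerate}
\end{theorem}

\subsection{Some notation}

In the estimates, $K$ is a compact subset of $U$, and $K'\subset U$ is a fixed compact neighbourhood of $K$. Constants $C$ and $c>0$ depend only on $a$, these sets and the parameters named in each statement. We write $\Var_Su$ for the variation of $u$ on a segment $S$. It is comparable to $\sum_i\int_S|\omega^i|$. Note that $(x,t)\mapsto(-x,-t)$ preserves the equation and reverses the sign of each $w^i$.

\subsection{A reminder on the Riccati equation}

\begin{lemma}\label{lem:ric}
Suppose that $u\in K'$ and $\int\widehat w_i\,dt\leq A\leq1$ along an $i^{\rm th}$ characteristic, for $t_0\leq t\leq t_0+\tau$. Take $t_0$ as the reference time. Then
\begin{align}
-w^i(t_0)&\leq \frac C\tau+C\int\rho_iq\,dt,\label{eq:ric1}\\
-w^i(t_0)&\leq e^{CA}\Bigl(\frac1\tau+\int|h_i|\,dt\Bigr).\label{eq:ric2}
\end{align}
On the interval $[t_0-\tau,t_0]$, the same bounds hold for $+w^i(t_0)$.
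\end{lemma}

\begin{proof}
By \eqref{eq:rv}, $v^i\leq m:=w^i(t_0)+C\int\rho_iq\,dt$ along the arc. If $m<0$, the positivity of $\rho_i(t_0+\tau)$ gives
\[
0<1+\int e^{-\int\alpha_i}v^i\,dt\leq1+c\tau m .
\]
This proves \eqref{eq:ric1}. Next, $y=-w^ie^{-\int\widetilde\alpha_i}$ satisfies
\begin{equation}\label{eq:y}
\dot y=e^{\int\widetilde\alpha_i}y^2-e^{-\int\widetilde\alpha_i}h_i .
\end{equation}
Hence $y\geq y_0+e^{-CA}\int_{t_0}^ty^2$, where $y_0=y(t_0)-e^{CA}\int|h_i|$. If $y_0>0$, this forces $\tau<e^{CA}/y_0$, which is \eqref{eq:ric2}. The last statement follows by reflection.
\end{proof}

\section{The bounds on the variation}\label{sec:var}

\subsection{The strength of the waves}

Fix $\bar u\in K$ and a small $r>0$. Let $\pi:\R^N\to B_{2r}(\bar u)\subset K'$ be a smooth map which is the identity near $\overline{B_r(\bar u)}$. In the next three lemmas we draw the characteristics with the speeds $\lambda_i(\pi(u))$. They then foliate the whole time--slab, and two of different families meet at most once. Where $|u-\bar u|\leq r$, they are the true characteristics.

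For a compact set $D$ on which $|u-\bar u|\leq r$, define
\[
M_i(D)=\int_\R\sup\bigl\{|v^i(z,t)|:(X_i(z,t),t)\in D\bigr\}\,dz,\qquad Q(D)=\iint_Dq\,dx\,dt,
\]
with $\sup\emptyset=0$.

\begin{lemma}\label{lem:M}\
\begin{enumerate}\renewcommand{\theenumi}{\alph{enumi}}
\item If a $C^1$--arc $\Gamma\subset D$ meets each $i^{\rm th}$ characteristic at most once, then $\int_\Gamma|\omega^i|\leq M_i(D)$. In particular, $\int\widehat w_k\,dt\leq C\sum_{m\neq k}M_m(D)$ along any arc of a $k^{\rm th}$ characteristic in $D$.
\item $Q(D)\leq C\sum_{l<m}M_l(D)M_m(D)$.
\item Let $\Sigma\subset D$ be a finite union of segments. Suppose that each point of a compact set $D'\subset D$ is joined to $\Sigma$, within $D$, by an arc of an $i^{\rm th}$ characteristic. Then $M_i(D')\leq\int_\Sigma|\omega^i|+CQ(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $\omega^i=v^i\,dz_i$. For (b), the map $(x,t)\mapsto(z_l,z_m)$ is injective, and
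\[
(\lambda_l-\lambda_m)w^lw^m\,dx\wedge dt=v^lv^m\,dz_l\wedge dz_m .
\]
For (c), use \eqref{eq:rv}. On a given characteristic, the supremum of $|v^i|$ in $D'$ is at most the sum of $|v^i|$ over the intersections with $\Sigma$, plus $C\int\rho_iq\,dt$ over the part in $D$. Integrate in $z_i$, using the area formula on $\Sigma$ and $\rho_i\,dz_i\,dt=dx\,dt$.
\end{proof}

\subsection{Non--characteristic segments}

\begin{lemma}\label{lem:glimm}
Given $K$ and $\beta\in(0,\pi/4]$, there are $\eps_0>0$ and $C$ with the following property. Let $S$ be a segment with $\Var_Su\leq\eps\leq\eps_0$, at some point of which $u=\bar u\in K$. Suppose that every direction $(\lambda_i(\bar u),1)$ makes an angle of at least $2\beta$ with $S$. Let $D$ be an isosceles triangle with base $S$ and base angles $\beta$, or a trapezium cut from it parallel to $S$, lying in the domain of $u$. Then
\[
\sup_D|u-\bar u|\leq C\eps,\qquad M_i(D)\leq C\eps,\qquad Q(D)\leq C\eps^2 .
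\]
\end{lemma}

\begin{proof}
Choose $r$ so small that all characteristics make an angle greater than $\beta$ with $S$. Let $D_s$ be the part of $D$ within distance $s$ of the line of $S$. Every characteristic, followed from a point of $D_s$ towards that line, stays in $D_s$ until it meets $S$.

Assume that $|u-\bar u|\leq r$ on $D_s$ and that $Q(D_s)\leq\eps$. Lemma~\ref{lem:M}(c) gives $M_i\leq C\eps$, and then (b) gives $Q\leq C\eps^2$. Integrating $du$ along a characteristic down to $S$, and using (a), we find $|u-\bar u|\leq C\eps$. For small $\eps_0$ this improves both assumptions. The lemma follows by continuity in $s$.
\end{proof}

\subsection{Arbitrary segments}

The next lemma allows the segment to be characteristic. The solution near it is then not determined by its values on it.

\begin{lemma}\label{lem:cross}
Given $K$ and $\Lambda>0$, there are $\eps_0,\delta_0>0$ and $C$ with the following property. Let $u$ be a $C^1$--solution on $\R\times[-1,1]$ with $u(0,0)=\bar u\in K$. Let $S=\{(\xi t,t):|t|\leq1\}$ with $|\xi|\leq\Lambda$, and suppose that $\Var_Su\leq\eps\leq\eps_0$. Then $u\in K'$ on the square $P=[-\delta_0,\delta_0]^2$, and
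\[
Q(P)\leq C\eps,\qquad \int_I|\partial_xu(x,0)|\,dx\leq C(|I|+\eps)
\]
for every interval $I\subset[-\delta_0,\delta_0]$.
\end{lemma}

\begin{proof}
Let $g>0$ be a lower bound for the gaps between the eigenvalues on $K$, with $g=1$ if $N=1$. Put $y=x-\xi t$ and $\mu_i=\lambda_i-\xi$. If $|\mu_i(\bar u)|\geq g/20$ for all $i$, it suffices to apply Lemma~\ref{lem:glimm} on both sides of $S$, with a small $\beta$.

Otherwise $|\mu_k(\bar u)|<g/20$ for some $k$. Choose $r$ so small that, along all characteristics,
\[
|\mu_k|\leq g/10,\qquad |\mu_j|\geq g/2\quad(j\neq k).
\]
By reflection it is enough to treat $y\geq0$. Let
\[
\Delta=\{y\geq0,\ |t|+2y/g\leq1\},\qquad D_s=S\cup\bigl(\Delta\cap\{z_k\leq s\}\bigr),\qquad s\leq s_0,
\]
where $s_0\in(0,g/10]$ will be chosen below. These compact sets increase continuously with $s$, and $D_s=S$ for $s<-g/10$. Assume that
\begin{equation}\label{eq:boot}
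|u-\bar u|\leq r\ \text{ on }D_s,\qquad Q(D_s)\leq\eps .
\end{equation}

\emph{The transversal families.} Let $j\neq k$, and follow a $j^{\rm th}$ characteristic from a point of $D_s$ in the direction of decreasing $y$. The function $|t|+2y/g$ does not increase. The label $z_k$ decreases, because $\rho_k\,dz_k=dy-\mu_k\,dt$ and $|\mu_k\,dt|\leq|dy|/5$. So the characteristic reaches $S$ within $D_s$, and Lemma~\ref{lem:M}(c) gives
\begin{equation}\label{eq:Mj}
M_j(D_s)\leq C\eps\qquad(j\neq k).
\end{equation}
For small $\eps_0$, it follows that $\int\widehat w_k\,dt\leq1$ along every arc of a $k^{\rm th}$ characteristic in $D_s$.

\emph{The parallel family.} Consider the $k^{\rm th}$ characteristic through $(z,0)$, where $0\leq z\leq s$. For $|t|\leq1/2$ it satisfies $y\leq3g/20$. So it stays in $D_s$ during that time, unless it meets $S$. Let $Z$ be the set of those $z$ for which it does not meet $S$ when $|t|\leq1/2$. For $z\in Z$, we apply \eqref{eq:ric1} in both time directions and get
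\[
|w^k(z,0)|\leq C+C\int_{-1/2}^{1/2}\rho_kq\,dt .
\]
The set $([0,s]\setminus Z)\times\{0\}$ is covered by Lemma~\ref{lem:M}(c) with $\Sigma=S$. Integrating in $z$ and using \eqref{eq:boot}, we obtain
\begin{equation}\label{eq:wk}
\int_I|w^k(z,0)|\,dz\leq C(|I|+\eps)\qquad\text{for all intervals }I\subset[0,s].
\end{equation}
Now follow the $k^{\rm th}$ characteristic from any point of $D_s$ towards $t=0$. Along it $|t|+2y/g$ decreases, so it reaches $S\cup([0,s]\times\{0\})$ within $D_s$. Lemma~\ref{lem:M}(c) and \eqref{eq:wk} yield
\begin{equation}\label{eq:Mk}
M_k(D_s)\leq C(s_0+\eps).
\end{equation}

\emph{Closing the argument.} Each product in Lemma~\ref{lem:M}(b) contains a transversal family. Thus \eqref{eq:Mj} and \eqref{eq:Mk} give
\[
Q(D_s)\leq C\eps(s_0+\eps).
\]
Each point of $D_s$ is joined to $S$ by a horizontal segment in $D_s$, so also $|u-\bar u|\leq C(s_0+\eps)$. The constants do not depend on $s_0$ or $\eps_0$. Choosing both small, we improve \eqref{eq:boot} by a factor of two. Hence \eqref{eq:boot}--\eqref{eq:Mk} hold for $s=s_0$. Finally, $D_{s_0}$ contains $P\cap\{y\geq0\}$ if $\delta_0$ is small.
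\end{proof}

\subsection{From one ray to the next}

For a time interval $J$, let $\Var(\xi;J)$ be the variation of $t\mapsto u(\xi t,t)$ on $J$. Write $V_t(\zeta)=u(\zeta t,t)$. By the equation,
\begin{equation}\label{eq:ray}
\partial_tV_t(\zeta)=-t^{-1}\bigl(a(V_t)-\zeta\bigr)V_t'(\zeta)=\sum_i(\zeta-\lambda_i)w^ie_i ,
\end{equation}
the last expression being valid where $u\in U$.

\begin{lemma}\label{lem:ray}
Given $K$ and $\Lambda$, there are $\eps_0,\delta>0$ and $C$ with the following property. Let $|\xi|\leq\Lambda$ and $0<t_1<t_2<T/2$. Suppose that $u(\xi t,t)\in K$ for $t\in[t_1/2,2t_2]$, and that $\Var(\xi;[t_1/2,2t_2])\leq\eps\leq\eps_0$. Then, for $t\in[t_1,t_2]$, the map $V_t$ takes $[\xi-\delta,\xi]$ into $K'$, and
\begin{gather}
\int_I|V_t'|\,d\zeta\leq C(|I|+\eps)\qquad\text{for all intervals }I\subset[\xi-\delta,\xi],\label{eq:slice}\\
\int_{\xi-\delta}^{\xi}\Var(\zeta;[t_1,t_2])\,d\zeta\leq C .\label{eq:avg}
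\end{gather}
The constant does not depend on $t_2/t_1$.
\end{lemma}

\begin{proof}
Let $\Sigma=\{t_1\leq t\leq t_2,\ \xi-\delta\leq x/t\leq\xi\}$. For $\tau\in[t_1,t_2]$, translate and rescale so that Lemma~\ref{lem:cross} applies to the piece $\tau/2\leq t\leq3\tau/2$ of the ray. If $\delta$ is small, the resulting square contains $\Sigma\cap\{\tau\leq t\leq(1+\delta)\tau\}$. This proves that $u\in K'$ on $\Sigma$, and it proves \eqref{eq:slice}. The pieces with $\tau=(1+\delta)^mt_1$ have bounded overlap, and $Q$ is invariant under scaling. Summing over $m$, we get $Q(\Sigma)\leq C\eps$.

Fix $i$, put $\zeta=x/t$, and let
\[
G=|\lambda_i-\zeta|-|\lambda_i-(\xi-\delta)| .
\]
Then $|G|\leq\delta$ on $\Sigma$, and $G=0$ on the left side of $\Sigma$. Along an $i^{\rm th}$ characteristic, $\dot\zeta=(\lambda_i-\zeta)/t$. Therefore $\dot G\leq-|\lambda_i-\zeta|/t+C\widehat w_i$ almost everywhere, and \eqref{eq:rv} gives
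\[
\frac d{dt}\bigl(G|v^i|\bigr)\leq\rho_i\Bigl(-\frac{|\lambda_i-\zeta|\,|w^i|}t+Cq\Bigr).
\]
The continuous form $G|w^i|(dx-\lambda_i\,dt)=G|v^i|\,dz_i$ has a bounded exterior derivative, so Stokes' theorem applies to it. We obtain
\[
\iint_\Sigma|\lambda_i-\zeta|\,|w^i|\,\frac{dx\,dt}t\leq CQ(\Sigma)+\int_{\partial\Sigma}|G|\,|\omega^i|\leq C .
\]
Here the top and bottom of $\Sigma$ are controlled by \eqref{eq:slice}, and the right side by the hypothesis. In view of \eqref{eq:ray}, summing over $i$ gives \eqref{eq:avg}.
\end{proof}

\section{The long--time behaviour and the lifespan}\label{sec:long}

\subsection{Convergence to a fan}

\begin{proposition}\label{prop:fan}
Let $u_n$ be solutions on $[0,T_n)$ with data $f_n$. Let $0<L_n<L_n'\leq T_n$, and suppose that
\[
R_n:=\frac{L_n'}{L_n}\to\infty,\qquad f_n(\pm L_n)\to u_\pm\in U,\qquad \int_{L_n\leq|x|\leq L_n'}|f_n'|\,dx\to0 .
\]
Assume one of the following.
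\begin{enumerate}
\item[$(\mathrm A')$] All $u_n$ take values in a compact set $\KK\subset U$.
\item[$(\mathrm B')$] Condition \textup{(B)} holds, $u_\pm=0$, and $\int_{|x|\leq L_n}\eta(f_n)\,dx=O(L_n)$.
\end{enumerate}
Then, along a subsequence, there are times $t_n$ with $t_n/L_n\to\infty$ such that $u_n(\xi t_n,t_n)$ converges locally uniformly to a fan $V$ from $u_-$ to $u_+$. In case $(\mathrm B')$, $V\equiv0$. Whenever $V$ is constant,
\[
\int_{-L_n}^{L_n}|f_n'|\,dx\to0 .
\]
\end{proposition}

\begin{proof}
We pass to subsequences without further mention. Take $K=\KK$ in case $(\mathrm A')$. In case $(\mathrm B')$, let $K\subset U$ be a closed ball about $0$.

\emph{Step 1: the outer regions.} Choose $b\geq1$ such that Lemma~\ref{lem:glimm} applies, with $\cot\beta=b$, to horizontal segments and to states near $u_\pm$. Put $\Lambda=2b$. In the triangle
\[
L_n+bt\leq x\leq L_n'-bt,\qquad t\geq0,
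\]
we then have $u_n\to u_+$ uniformly and $M_i\to0$. The mirror image holds on the left. Let $J_n^0=[R_n^{1/3}L_n,R_n^{2/3}L_n]$. For any fixed $A>\Lambda$ and large $n$, the triangles contain all points with $t\in J_n^0$ and $\Lambda\leq|x|/t\leq A$. The ray of speed $\xi_0=\Lambda$ is transversal to all characteristics there, so $\Var_n(\xi_0;J_n^0)\to0$.

\emph{Step 2: crossing the rays.} Call a sequence of time intervals \emph{long} if the ratio of their end points tends to infinity. Suppose that we have $\xi_m\in(-\Lambda,\Lambda]$ and long intervals $J_n^m$ such that
\[
\Var_n(\xi_m;J_n^m)\to0,\qquad u_n(\xi_mt,t)\in K\quad\text{for }t\in J_n^m .
\]
Lemma~\ref{lem:ray} applies on $\widehat J_n^m=[2\min J_n^m,\frac12\max J_n^m]$, with $\eps\to0$. By \eqref{eq:avg} and Fatou's lemma, there is $\xi_{m+1}\in[\xi_m-\delta,\xi_m-\delta/2]$ for which $\Var_n(\xi_{m+1};\widehat J_n^m)$ is bounded along a subsequence. Divide $\widehat J_n^m$ into pieces of equal logarithmic length, letting their number tend to infinity so slowly that they remain long. One of them, $J_n^{m+1}$, satisfies $\Var_n(\xi_{m+1};J_n^{m+1})\to0$.

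We stop if $\xi_{m+1}\leq-\Lambda$. We also stop if, for infinitely many $n$, $u_n$ takes a value outside $K$ on this piece of the ray, and we then keep only those $n$. Otherwise we repeat the step. Since $\delta$ is fixed, the process ends after finitely many steps, at a speed $\xi_*$ and with long intervals $J_n$. These are contained in all the $\widehat J_n^m$ that were used.

\emph{Step 3: the limit.} By \eqref{eq:ray} and \eqref{eq:avg}, the integral over $J_n$, with respect to $dt/t$, of
\[
\int_{\xi_*}^\Lambda\bigl|(a(V_{n,t})-\zeta)V_{n,t}'\bigr|\,d\zeta
\]
is bounded. So there are $t_n\in J_n$ such that $V_n=V_{n,t_n}$ satisfies
\begin{equation}\label{eq:Vn}
\int_{\xi_*}^\Lambda\bigl|(a(V_n)-\zeta)V_n'\bigr|\,d\zeta\to0,\qquad \int_I|V_n'|\,d\zeta\leq C|I|+o(1).
\end{equation}
The second bound comes from \eqref{eq:slice} and is uniform over intervals $I\subset[\xi_*,\Lambda]$. By the Arzel\`a--Ascoli argument, $V_n$ converges uniformly to a Lipschitz map $V:[\xi_*,\Lambda]\to K'$. Since $V_n'$ is bounded in $L^1$, we may pass to the limit and obtain \eqref{eq:fan}.

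In case $(\mathrm A')$, the second stopping rule never applies, so $\xi_*\leq-\Lambda$. In case $(\mathrm B')$, integrate $\partial_t\eta(u_n)+\partial_x\psi(u_n)=0$ over $|x|\leq L_n+\Lambda t$, $0\leq t\leq t_n$. By Step 1, $u_n\to0$ uniformly on the two lateral sides. Hence
\[
\int_{-\Lambda}^\Lambda\eta\bigl(u_n(\zeta t_n,t_n)\bigr)\,d\zeta\leq O(L_n/t_n)+o(1)\to0 .
\]
It follows that $V=0$ on $[\xi_*,\Lambda]\cap[-\Lambda,\Lambda]$. If $\xi_*>-\Lambda$, the second stopping rule and $\Var_n(\xi_*;J_n)\to0$ would put $V(\xi_*)$ outside the interior of $K$, which is impossible. So again $\xi_*\leq-\Lambda$. In both cases, Step 1 extends $V$ to a fan from $u_-$ to $u_+$ and gives the convergence on $\R$.

\emph{Step 4: constant limits.} Let $V\equiv\bar u$, and let $d>0$. At distance greater than $d$ from the eigenvalues of $a(\bar u)$, the matrix $a(V_n)-\zeta$ is uniformly invertible for large $n$. By \eqref{eq:Vn}, the variation of $V_n$ there tends to zero. On the remaining intervals it is at most $Cd+o(1)$. Therefore $\int_{-\Lambda}^\Lambda|V_n'|\to0$.

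Now apply Lemma~\ref{lem:glimm} backwards in time from the segment $\{|x|\leq\Lambda t_n\}\times\{t_n\}$. The trapezium reaching down to $t=0$ contains $[-L_n,L_n]\times\{0\}$. So the variation of $f_n$ on this interval tends to zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:global} and of Theorem~\ref{thm:main}(i)}

Let $u$ be global with admissible data. Take $u_n=u$, $L_n=n$ and $L_n'=2^{p_n}n$. By \eqref{eq:adm}, Proposition~\ref{prop:fan} applies if $p_n\to\infty$ slowly enough. In case (B), note that $\eta(f)$ is bounded. If the limiting fan is constant, then $f'\equiv0$, and $u$ is constant by Lemma~\ref{lem:glimm}. This proves the implication (1)$\Rightarrow$(2), the convergence statement, and Theorem~\ref{thm:main}(i).

Conversely, let $V$ be a fan as in (2). Choose a smooth non--decreasing function $\zeta_0$, constant near $\pm\infty$, whose range contains all the $E_i$. Arrange that $\zeta_0'=0$ wherever $\zeta_0$ equals an end point of some $E_i$. Burgers' equation $\partial_t\zeta+\zeta\partial_x\zeta=0$ has a global smooth solution with data $\zeta_0$. Its gradient vanishes wherever $\zeta$ equals such an end point. Hence $u=V\circ\zeta$ is $C^1$, and it solves \eqref{eq:pde} by \eqref{eq:fan}. \qed

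\subsection{Proof of Theorem~\ref{thm:main}(ii)}

We first claim that, for any $\vartheta_0>0$, there is $C_0$ such that
\begin{equation}\label{eq:small}
T\geq C_0L\quad\Longrightarrow\quad\vartheta\leq\vartheta_0 .
\end{equation}
Otherwise there are solutions with $T_n\geq nL_n$ and $\vartheta_n>\vartheta_0$. Apply Proposition~\ref{prop:fan} with $L_n'=nL_n$. The limiting fan is constant in both cases (A) and (B). Thus $\vartheta_n\to0$ along a subsequence, a contradiction.

Now let $\vartheta\leq\vartheta_0$, with $\vartheta_0$ small. Lemma~\ref{lem:glimm}, applied to arbitrarily large trapezia, gives on the whole time--slab
\begin{equation}\label{eq:slab}
|u|\leq C\vartheta,\qquad Q\leq C\vartheta^2,\qquad\int\widehat w_i\,dt\leq C\vartheta\quad\text{along each $i^{\rm th}$ characteristic.}
\end{equation}
It also shows that $u=0$ for $|x|\geq\ell+bt$, with $b$ as above. Integrating \eqref{eq:ric1} over $z\in[-\ell,\ell]$, we bound the negative part of $w^i$ by
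\[
\int\bigl(w^i(z,0)\bigr)_-\,dz\leq C\ell/T+C\vartheta^2 .
\]
On the other hand, since $\int f'\,dz=0$,
\[
\int w^i(z,0)\,dz=\int\bigl(e^{\star i}(f)-e^{\star i}(0)\bigr)f'\,dz=O(\vartheta^2).
\]
Hence $\vartheta\leq C\ell/T+C\vartheta^2$. For small $\vartheta_0$, this gives
\begin{equation}\label{eq:life}
\vartheta T\leq C\ell .
\end{equation}
Together with \eqref{eq:small}, this proves (ii) and the first assertion of (iii). \qed

\section{The description of the shock}\label{sec:shock}

We prove the rest of Theorem~\ref{thm:main}(iii). We use the following facts from the classical local theory \cite{LY}. A compactly supported $C^1$--solution can be continued, uniquely, as long as it stays in a compact subset of $U$ and $\partial_xu$ stays bounded. For the coefficients and data in (c), it is $C^2$.

By \eqref{eq:small}, we may take $\vartheta$ and $\ell/t_\star$ as small as we please. Then \eqref{eq:slab} and \eqref{eq:life} hold with $T=t_\star$, and $w$ is unbounded on $[0,t_\star)$. The ranges of the different speeds are separated by some $\sigma>0$.

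\subsection{The bounds on the first order quantities}

Let $W(t)=\max_{i,x}|w^i(x,t)|$. Let $W_2(t)$ be the supremum over $x$ of the second largest of the numbers $|w^i(x,t)|$, with $W_2=0$ if $N=1$. Since $|h_i|\leq CW_2\widehat w_i$, \eqref{eq:slab} gives
\begin{equation}\label{eq:h}
\int|h_i|\,dt\leq C\vartheta\sup W_2
\end{equation}
on any arc of an $i^{\rm th}$ characteristic, the supremum being over the corresponding times.

Fix $T'<t_\star$. Put $d(t)=\min\{t,T'-t\}$ and $B=\sup_{t\leq T'}d(t)W(t)<\infty$. Applying \eqref{eq:ric2} in both directions, with $\tau=d/2$, we find $B\leq C+C\vartheta B$. Hence
\begin{equation}\label{eq:W}
W(t)\leq C/\min\{t,t_\star-t\}.
\end{equation}

Next, suppose that $W_2\leq B$ on $[t_1,t]$, for some $B$ with $\vartheta Bt\leq c$, where $c$ is small. Consider an $i^{\rm th}$ characteristic on which $w^i(t_1)=0$. By \eqref{eq:w}, \eqref{eq:slab} and \eqref{eq:h}, we have $|w^i|\leq C\vartheta B+C\int(w^i)^2$ along it. So, by continuity,
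\begin{equation}\label{eq:gain}
|w^i|\leq C\vartheta B\quad\text{on }[t_1,t].
\end{equation}
If $t_1\geq\ell$, the support of $u$ at time $t_1$ lies in $|x|\leq2bt_1$. Let $\kappa=2+4b/\sigma$. If also $t\geq\kappa t_1$, then at most one of the $N$ backward characteristics from $(x,t)$ meets this support at time $t_1$. In that case \eqref{eq:gain} gives $W_2(t)\leq C\vartheta B$.

We use this twice. We may assume $t_\star\geq2\kappa^2\ell$, so that $W_2\leq C/\ell$ on $[\ell,\kappa^2\ell]$ by \eqref{eq:W}. Taking $t_1=\ell$, we get
\[
W_2\leq B_1:=C\vartheta/\ell\quad\text{on }[\kappa\ell,\kappa^2\ell].
\]
Now take $t_1=\kappa\ell$ and $B=2B_1$. By \eqref{eq:life}, $\vartheta Bt_\star\leq C\vartheta\leq c$. So for $t\geq\kappa^2\ell$, the bound $W_2\leq2B_1$ on $[\kappa\ell,t]$ implies $W_2(t)\leq C\vartheta B_1\leq B_1$. By continuity,
\begin{equation}\label{eq:W2}
W_2\leq C\vartheta/\ell\quad\text{on }[\kappa\ell,t_\star).
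\end{equation}

Put $C_1=2(1+2b\kappa)$. Characteristics with $|z_i|\geq C_1\ell/2$ stay in the region where $u=0$ until time $\kappa\ell$. By \eqref{eq:gain}, \eqref{eq:rv} and \eqref{eq:life},
\begin{equation}\label{eq:out}
|w^i|\leq C\vartheta^2/\ell,\qquad|\log\rho_i|\leq C\vartheta\qquad\text{for }|z_i|\geq C_1\ell/2 .
\end{equation}
Finally, $|\dot v^i|\leq C\widehat w_i(|v^i|+W_2\rho_i)$, where $W_2$ is bounded on $[0,t_\star)$ by \eqref{eq:W2}. Together with \eqref{eq:rv}, \eqref{eq:slab} and Gronwall's lemma, this bounds $\rho_i$ and $v^i$. We have proved (a).

\subsection{The inverse density of characteristics}

Since $w$ is unbounded and $v^i$ is bounded, there are an index $i$ and points $(z_n,t_n)$, with $t_n\to t_\star$, at which $\rho_i\to0$. By \eqref{eq:out}, we may assume that $z_n\to z$. Integrating \eqref{eq:rv} backwards gives
\[
\rho_i(z_n,t)\leq C\rho_i(z_n,t_n)+C(t_n-t)\sup|v^i|\qquad(t<t_n).
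\]
In the limit, $\rho_i(z,t)\leq C(t_\star-t)\sup|v^i|$, which tends to zero.

By \eqref{eq:w}, $W\leq2W_0$ for $t\leq c/W_0$. Hence $t_\star^{-1}\leq CW_0$, and \eqref{eq:W} gives $W\leq CW_0$ on $[0,t_\star/2]$. Since $\vartheta\leq C\ell W_0$, \eqref{eq:W2} shows that $W_2\leq CW_0$ throughout. Thus $\int|h_i|\,dt\leq C\vartheta W_0$, and \eqref{eq:ric2} yields
\[
W_0^-\leq e^{C\vartheta}\bigl(t_\star^{-1}+C\vartheta W_0\bigr).
\]
Conversely, \eqref{eq:y} shows that $y\geq-CW_0$ and that $y_+\leq W_0^-+C\vartheta W_0+e^{C\vartheta}\int_0^ty_+^2$ on every characteristic. As $w$ is unbounded, this requires
\[
t_\star^{-1}\leq e^{C\vartheta}\bigl(W_0^-+C\vartheta W_0\bigr).
\]
These two inequalities complete the proof of (b).

\subsection{The bounds on the second order quantities}

It suffices to consider $t\geq t_\star-\tau$, for a small $\tau$. The strips are then disjoint. Write $\mathcal L_j=\partial_t+\lambda_j\partial_x$.

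By \eqref{eq:out}, a point outside the interiors of all the strips is at horizontal distance at least $\ell/2$ from each set $\{|z_j|\leq C_1\ell/2\}$. For small $\tau$, $w$ is therefore bounded in its backward triangle of dependence down to time $t_\star-\tau$. Differentiate \eqref{eq:w} and $\mathcal L_j\log\rho_j=\partial_x\lambda_j$ with respect to $x$. This gives a linear system with bounded coefficients in that triangle. By Gronwall's lemma, $\partial_xw^j$ and $\partial_x\log\rho_j$ are uniformly bounded outside the strips and on their boundaries.

Inside $\RR_i$ we use the coordinates $(z,t)=(z_i,t)$. There $\partial_tu$, $\partial_zu$, $\partial_t\rho_i$, $\partial_tv^i$ and all $w^m$ with $m\neq i$ are bounded. Let $\phi$ be either $w^j$ or $\log\rho_j$, where $j\neq i$. The equation for $\phi$ contains no term $(w^i)^2$, so it reads
\begin{equation}\label{eq:phi}
\rho_i\mathcal L_j\phi=\rho_i\partial_t\phi+(\lambda_j-\lambda_i)\partial_z\phi=\rho_iH_0+v^iH_1 .
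\end{equation}
Here $H_0$ and $H_1$ are polynomials in $(w^m)_{m\neq i}$ whose coefficients are $C^1$--functions of $u$, and $H_1$ has degree at most one.

Let $P$ be the supremum of $|\partial_t\phi|$ over all such $\phi$ and over $\RR_i\cap\{t_\star-\tau\leq t\leq t'\}$, where $t'<t_\star$. Differentiate \eqref{eq:phi} in $t$, and use \eqref{eq:phi} itself to eliminate $\partial_z\phi$. This gives
\[
|\mathcal L_j\partial_t\phi|\leq C'/\rho_i+\bigl(C'+C|w^i|\bigr)P,
\]
where $C'$ depends on the solution but not on $\tau$ or $t'$. Along a $j^{\rm th}$ characteristic in $\RR_i$, we have $dt/\rho_i=dz/(\lambda_j-\lambda_i)$. Hence $\int dt/\rho_i\leq C\ell$, while $\int|w^i|\,dt\leq C\vartheta$. Integrating back to the boundary of the strip or to time $t_\star-\tau$, we obtain
\[
P\leq C''+(C'\tau+C\vartheta)P,
\]
with $C''$ independent of $t'$. For small $\tau$ and $\vartheta$, this bounds $\partial_t\phi$. Then \eqref{eq:phi} bounds $\partial_z\phi$, and so the derivatives of $\rho_j$ and $v^j=\rho_jw^j$ are bounded for $j\neq i$.

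Finally, \eqref{eq:rv} is a linear system for $(\rho_i,v^i)$ whose coefficients now have bounded $z$--derivatives. Gronwall's lemma bounds $\partial_z\rho_i$ and $\partial_zv^i$. This proves (c), and with it Theorem~\ref{thm:main}. \qed

\section{Two systems with global solutions}\label{sec:examples}

\subsection{A closed fan}

On $\R^3$, let $a$ have the following eigenvectors, which are everywhere independent, and the following eigenvalues:
\begin{align*}
&(-1,0,0), &\lambda_1&=4-\arctan u^1,\\
&(1,\cos u^1,\sin u^1), &\lambda_2&=\arctan u^1,\\
&(0,-\sin u^1,\cos u^1), &\lambda_3&=-4+\arctan(u^3\cos u^1-u^2\sin u^1).
\end{align*}
The ranges of the eigenvalues are separated, and each eigenvalue has a positive derivative along its eigenvector. The second rarefaction curve $(s,\sin s,1-\cos s)$, $0\leq s\leq2\pi$, leads from $0$ to $(2\pi,0,0)$. The first rarefaction curve leads from there back to $0$. Together they form a closed fan, and Theorem~\ref{thm:global} gives Theorem~\ref{thm:examples}(i).

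\subsection{Small periodic solutions}

We start from a smooth solution of the resonance equations of Majda and Rosales \cite{MR}. For gas dynamics, such solutions were found by Pego \cite{Pego}, and exact periodic waves were constructed by Temple and Young \cite{TY}. In that setting one field is linearly degenerate. Here all fields are genuinely non--linear, and we make approximate solutions exact by changing the system. The resulting system is not claimed to be in conservation form.

Let $(c_1,c_2,c_3)=(1,0,-1)$, let $\nu>0$ be small, and let $\{j,l,m\}=\{1,2,3\}$. Let $a_0$ be the matrix of the system
\[
\partial_tu_j+\partial_x\bigl(c_ju_j+\tfrac\nu2u_j^2+2u_lu_m\bigr)=0 .
\]
Its eigenvalues are $c_j+\nu u_j+O(|u|^2)$, so it is strictly hyperbolic and genuinely non--linear near $0$. For $u=\eps\phi(x-\eps t,t)$, the system becomes
\begin{equation}\label{eq:res}
(\partial_t+c_j\partial_x)\phi_j+\eps\,\partial_x\mathcal N_j(\phi)=0,\qquad\mathcal N_j(\phi)=-\phi_j+\tfrac\nu2\phi_j^2+2\phi_l\phi_m .
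\end{equation}
The phases $\theta_1=x-t$, $\theta_2=-2x$ and $\theta_3=x+t$ have sum zero. We work with smooth functions on the torus $\{\theta\in(\R/2\pi\mathbb Z)^3:\sum\theta_j=0\}$, and parity refers to $\theta\mapsto-\theta$. Let $P_j$ be the average over the level sets of $\theta_j$. Fourier series show that, for even $F$, the equation $(\partial_t+c_j\partial_x)\varphi=\partial_xF$ has an even solution whenever $P_jF$ is constant.

\emph{The leading term.} Take $\phi_j^0=\sigma_j(\theta_j)$, with $\sigma_j$ even and of mean zero. Then $P_j\mathcal N_j(\phi^0)$ is constant exactly when
\[
\mathcal F_j(\sigma):=\Pi\bigl(-\sigma_j+\tfrac\nu2\sigma_j^2+2\sigma_l*\sigma_m\bigr)=0 .
\]
Here $\Pi$ removes the mean, and the convolution is normalised by $1/2\pi$. For $\nu=0$, a solution is $\sigma_j=\cos$. At this solution, $d\mathcal F$ is $-\mathrm{id}$ on the modes $\cos n\theta$ with $n\geq2$. On the mode $\cos\theta$ it is $(k_j)\mapsto(-k_j+k_l+k_m)$, which is invertible.

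The implicit function theorem, in the space of even $C^2$--functions of mean zero, gives for small $\nu$ a solution $\sigma$ close to $(\cos,\cos,\cos)$ with $d\mathcal F(\sigma)$ invertible. Fix such a $\nu>0$. Convolution with $\sigma_l$ gains two derivatives, and $1-\nu\sigma_j\neq0$. Hence $\sigma$ is smooth, and $d\mathcal F(\sigma)^{-1}$ preserves smoothness.

\emph{The higher terms.} Seek $\phi=\sum_{p\leq M}\eps^p\phi^p$ with even coefficients, and let $\mathcal N_j^p$ be the coefficient of $\eps^p$ in $\mathcal N_j(\phi)$. If $P_j\mathcal N_j^{p-1}$ is constant, we can solve $(\partial_t+c_j\partial_x)\phi_j^p=-\partial_x\mathcal N_j^{p-1}$. Adding $k_j(\theta_j)$ to $\phi_j^p$ changes $\Pi P_j\mathcal N_j^p$ by $d\mathcal F_j(\sigma)k$. So we can also make $P_j\mathcal N_j^p$ constant, and continue. For every $M$ we thus solve \eqref{eq:res} up to an error $\eps^{M+1}R$, where $R$ is odd on the torus and polynomial in $\eps$.

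\emph{Removing the error.} Put $\Phi=(\cos\theta_1,\cos\theta_2,\cos\theta_3)$, which never vanishes. By Whitney's theorem \cite{Whi}, a smooth periodic function which is even in $\theta_1$ and in $\theta_3$ separately is a smooth function of $\cos\theta_1$ and $\cos\theta_3$. Split a function according to its parities in $\theta_1$ and $\theta_3$, and use
\[
\sin\theta_1\sin\theta_3=\cos\theta_1\cos\theta_3-\cos\theta_2 .
\]
It follows that every even function is a smooth function of $\Phi$. Likewise, every odd function is a combination of $\sin\theta_1$ and $\sin\theta_3$ with such coefficients. Hence
\[
\phi=\Psi_\eps(\Phi),\qquad R=B_\eps(\Phi)\,\partial_x\Phi,
\]
with $\Psi_\eps$ and the matrix $B_\eps$ smooth on $\R^3$ and polynomial in $\eps$.

We may take $\Psi_0=\psi_1\times\psi_2\times\psi_3$, where $\sigma_j=\psi_j\circ\cos$. Since $\sigma_j$ is $C^2$--close to $\cos$, we have $\psi_j'>0$ on $[-1,1]$. So, for small $\eps$, $\Psi_\eps$ is a diffeomorphism on a fixed neighbourhood of $[-1,1]^3$. Let $\chi$ be a cut--off function equal to $1$ near the range of $\phi^0$, with support close to that range and not containing $0$. Define
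\[
b_M(v)=\eps^{M+1}\Bigl(\chi\cdot\bigl(B_\eps(d\Psi_\eps)^{-1}\bigr)\circ\Psi_\eps^{-1}\Bigr)(v/\eps).
\]
For small $\eps$, the function $u=\eps\phi(x-\eps t,t)$ solves exactly
\[
\partial_tu+\bigl(a_0(u)-b_M(u)\bigr)\partial_xu=0 .
\]
For fixed $M$, both $\|b_M\|_{C^M}$ and $\|u\|_{C^M}$ are $O(\eps)$. The support of $b_M$ and the range of $u$ lie in a shell $c\eps\leq|v|\leq C\eps$.

Choose $\eps=\eps_M$ successively so small that these shells are disjoint and both norms are at most $2^{-M}$. Then $a=a_0-\sum_Mb_M$ is smooth and agrees with $a_0$ to infinite order at $0$. All the solutions just constructed solve the system with matrix $a$. This proves Theorem~\ref{thm:examples}(ii). \qed

\section{Application to electromagnetic plane waves in non--linear crystals}\label{sec:crystal}

In \cite[Section~5]{CP}, the unknown is $u=(D_y,D_z,B_y,B_z)$, and the energy density is $\mathcal E=\frac12|B|^2+\mathfrak G(D)$ with
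\[
\mathfrak G=\tfrac12K_1D_y^2+\tfrac12K_2D_z^2+C_{111}D_y^3+C_{112}D_y^2D_z+C_{122}D_yD_z^2+C_{222}D_z^3 .
\]
With $E=\partial\mathfrak G/\partial D$, Maxwell's equations are
\[
\partial_tD_y=-\partial_xB_z,\quad\partial_tD_z=\partial_xB_y,\quad\partial_tB_y=\partial_xE_z,\quad\partial_tB_z=-\partial_xE_y .
\]
The squares of the characteristic speeds are the eigenvalues of the Hessian of $\mathfrak G$. Let $\Omega$ be the set where this Hessian is positive definite, that is, where all the speeds are real and non--zero.

\begin{corollary}
Let $0<K_2<K_1<1$ and $C_{111}C_{222}\neq0$. Then no non--zero plane wave with values in $\Omega$, whose data are admissible with end states $0$, is global. For compactly supported data, Theorem~\ref{thm:main}\textup{(ii)} and \textup{(iii)} hold with $L=\ell+\int\mathcal E(f)\,dx$.
\end{corollary}

\begin{proof}
Under these conditions the system is strictly hyperbolic and genuinely non--linear near $0$, by \cite[Section~5.2]{CP}. The Hessian of $\mathfrak G$ is affine in $D$, so $\Omega$ is convex. On $\Omega$, the function $\mathcal E$ is strictly convex, and it vanishes to second order at $0$. Therefore (B) holds with $\eta=\mathcal E$ and with the Poynting flux $\psi=E_yB_z-E_zB_y$.
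\end{proof}

The fields in this corollary may be strong enough for the speeds of the two polarisations to coincide, or for genuine non--linearity to fail, at some of the states they reach.

\end{document}
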